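\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}

\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Rep}{\mathrm{Rep}\,}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Alt}{\mathrm{Alt}\,}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\epf}{\hfill $\Box$ \medskip}

\title{Unitary Tensor Categories with the Spectral Measure\\ of a Compact Lie Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every rigid $C^{\ast}$-tensor category with the fusion rules of a compact connected Lie group $G$ is the representation category of a $q$-deformation of $G$, twisted by a 3-cocycle on the dual of the centre. Neither a braiding nor a fibre functor is assumed. For $G$ simple and simply connected we prove the same for the fusion rules at every sufficiently large level $k$. The joint spectral measure of the McKay graphs $\mathcal{A}_k(G)$, for $k$ large or infinite, is therefore a complete invariant up to these deformations.
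\end{abstract}

{\footnotesize
\tableofcontents
}

\section{Introduction}

Banica and Bisch \cite{BB} computed the spectral measures of the principal graphs of small index. Evans and Pugh extended this work to $SU(3)$ \cite{EP1} and to $G_2$ \cite{EP2}, where they found the joint spectral measures of the McKay graphs $\mathcal{A}_{\infty}(G_2)$, of their truncations $\mathcal{A}_k(G_2)$, and of the exceptional nimreps. For later work on the corresponding quantum subgroups see \cite{Gan, Hill}. In each case one starts from a category built from a group or a loop group, and calculates an invariant. Here we ask how much of the category the invariant remembers.

By a \emph{unitary tensor category} we mean a rigid $C^{\ast}$-tensor category with simple unit, direct sums and subobjects, such as the even part of a subfactor of finite index. Suppose that it is generated by objects $X_1,\ldots,X_r$ whose fusion matrices are normal and commute. Their \emph{joint spectral measure} is the probability measure on $\mathbb{C}^r$ whose moments are the dimensions of the spaces $\Hom(1, \bigotimes_i X_i^{\otimes a_i} \otimes \overline{X}_i^{\otimes b_i})$. For a simply connected compact simple Lie group $G$, let $\widetilde{\nu}_{\infty}$ be this measure for the fundamental representations, that is, the image of Haar measure under the fundamental characters. Let $\widetilde{\nu}_k$ be the corresponding measure for the fusion category $\C(\g,k)$ at level $k$. These are the measures of $\mathcal{A}_{\infty}(G)$ and $\mathcal{A}_k(G)$.

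It is easy to recover the fusion rules from $\widetilde{\nu}_k$ (Proposition \ref{prop:measure}). The question is then a long-standing one: which categories have the fusion rules of $G$? For quantum groups it goes back to Woronowicz \cite{Wor}. It was answered for $SU(2)$ in \cite{FK, Ban}, and for $SU(n)$ by Kazhdan and Wenzl \cite{KW}, with the unitary case treated in \cite{Jor}. The groups $SO(3)$ and $SO(4)$ are studied in \cite{Mro, CE}. Assuming a braiding, there are classifications for the orthogonal and symplectic series \cite{TW} and for $G_2$ \cite{MW}. For $G_2$ see also the work on categories generated by a trivalent vertex \cite{MPS}. These proofs analyse the tensor powers of one small representation, and so depend on the Lie type. We know of no earlier result that covers all types without a braiding.

For a compact connected Lie group $G$, let $P$ be the character lattice of a maximal torus and $Q$ the root lattice. A category with the fusion rules of $G$ is graded by $P/Q$, the dual of the centre. Its associator can therefore be multiplied by a 3-cocycle $\Phi$ on $P/Q$, and we denote the result by a superscript $\Phi$.

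\begin{Thm} \label{thm:main}
Let $G$ be a compact connected Lie group. Every unitary tensor category with the fusion rules of $G$ is unitarily monoidally equivalent to $(\Rep G_q)^{\Phi}$. Here $G_q$ is the Drinfeld--Jimbo deformation, with one parameter in $(0,1]$ for each simple factor, and $\Phi \in Z^3(P/Q,\mathbb{T})$.
\end{Thm}

\begin{Thm} \label{thm:level}
Let $G$ be simple and simply connected. There is a $k_0$ such that, for $k \geq k_0$, every unitary fusion category with the fusion rules of $\C(\g,k)$ is monoidally equivalent to $\C(\g,k)^{\Phi}$ for some $\Phi \in Z^3(P/Q,\mathbb{T})$.
\end{Thm}

\begin{Cor} \label{cor:measure}
Let $G$ be simple and simply connected, and let $X_1,\ldots,X_r$ generate a unitary tensor category $\C$ and have joint spectral measure $\widetilde{\nu}_k$. If $k = \infty$ then $\C \simeq (\Rep G_q)^{\Phi}$, where $q \in (0,1]$ is determined by $d(X_1)$. If $k_0 \leq k < \infty$ then $\C \simeq \C(\g,k)^{\Phi}$.
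\end{Cor}

For $G_2$, $F_4$ and $E_8$ there is no twist. Thus the measure of $\mathcal{A}_{\infty}(G_2)$ found in \cite{EP2}, together with one Jones index, determines the category, and the existence of a braiding is a consequence. We also obtain the classification of compact quantum groups of non-Kac type with the fusion rules and dimensions of a simply connected simple group (Corollary \ref{cor:cqg}), which extends the result of \cite{NY2} for $SU(n)$. Unitarity is essential to our method, and we do not treat non-unitary categories. The level $k_0$ is not effective.

The main step is to construct, from the fusion rules and positivity alone, the functors of restriction to the maximal torus and to the Levi subgroups of semisimple rank one. They appear as limits of the operation of tensoring with a very large simple object. The Levi subgroups then supply the Chevalley generators of the quantum group. The category of bounded natural transformations in which we take the limits is borrowed from the theory of categorical Poisson boundaries \cite{NY3}. Estimates similar to our Lemma \ref{lem:key} were proved for Jones--Wenzl projections in \cite{VV}, and are studied for $G_q$ itself in \cite{BGN}. The expectation values of Lemma \ref{lem:expect} are modelled on those of \cite{EV}, and the twisted quantum groups that we arrive at were introduced in \cite{NY1}.

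The paper is organised as follows. Section \ref{sect:type} recovers the fusion rules from the measure and studies the dimension function. In Section \ref{sect:levi} we construct the restriction functors, and in Section \ref{sect:infty} we use them to prove Theorem \ref{thm:main}. Section \ref{sect:level} deduces Theorem \ref{thm:level} by a deformation argument.

\section{Categories with the fusion rules of $G$} \label{sect:type}

Let $\alpha_i$, $i \in I$, be the simple roots of $G$. We write $\mu_i = \langle \mu, \alpha_i^{\vee} \rangle$ for $\mu \in P$, and $a_{ij} = \langle \alpha_j, \alpha_i^{\vee} \rangle$. The dominant weights are denoted by $P_+$, and the sums of simple roots by $Q_+$. A unitary tensor category $\C$ is \emph{of type $G$} if its simple objects $V_{\lambda}$ are labelled by $P_+$ and multiply as the representations of $G$ do. Every object $V$ then has a classical character $\chi_V \in \mathbb{Z}[P]$, and we speak of its weights and its restrictions to subgroups in this sense.

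We write $d$ for the standard dimension and $\tr$ for the normalised standard trace \cite{LR, NT}, and put $d(\lambda) = d(V_{\lambda})$. If $V_{\kappa} \subset V \otimes V_{\lambda}$ then $V_{\lambda} \subset \overline{V} \otimes V_{\kappa}$, so $d(\kappa) \geq d(\lambda)/d(V)$. Hence minimal projections of $\End(V \otimes V_{\lambda})$ have trace at least $d(V)^{-2}$, and
\begin{equation} \label{eqn:norm}
\|a\| \leq d(V)^2 \, \tr(a) \qquad \textrm{for positive } a \in \End(V \otimes V_{\lambda}).
\end{equation}

Let $q_i > 0$ satisfy $q_i^{a_{ij}} = q_j^{a_{ji}}$, which leaves one parameter for each simple factor. The objects of $\Rep G_q$ are the finite-dimensional $P$-graded Hilbert spaces with operators $E_i$ of degree $\alpha_i$ that satisfy the quantum Serre relations and
\begin{equation} \label{eqn:Uq}
E_i E_j^{\ast} - q_i^{-a_{ij}} E_j^{\ast} E_i = \delta_{ij} \, q_i^{\mu_i} [\mu_i]_{q_i} \qquad \textrm{on vectors of weight } \mu.
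\end{equation}
Here $[n]_q = (q^n - q^{-n})/(q-q^{-1})$ and $[n]_1 = n$. On a tensor product $E_i$ acts as $E_i \otimes 1 + q_i^{\mu_i} \otimes E_i$. This is the usual presentation \cite{NT}, with $F_i = E_i^{\ast} K_i^{-1}$. The category is of type $G$, and inverting a parameter gives an equivalent category.

\subsection{From spectral measures to fusion rules}

\begin{Prop} \label{prop:measure}
Let $G$ be simple and simply connected, and let $k \leq \infty$ be large enough for all fundamental weights to have level at most $k$. If $X_1,\ldots,X_r$ generate $\C$ and have joint spectral measure $\widetilde{\nu}_k$, then $\C$ has the fusion rules of $G$ at level $k$.
\end{Prop}
\pf
The fusion ring of $\C$ is a lattice in which the simple objects are an orthonormal basis. Inner products of polynomials in the $X_i$ and $\overline{X}_i$ are computed by the measure. So substituting $X_i$ for the fundamental characters defines an isometric $\ast$-homomorphism from the level $k$ fusion ring to that of $\C$. The images $x_{\lambda}$ of the irreducible characters are orthonormal, hence are distinct simple objects up to sign. The object $\bigotimes_i X_i^{\otimes \lambda_i}$ contains $x_{\lambda}$ with positive coefficient, so the sign is $+$. The $x_{\lambda}$ exhaust the simple objects because the $X_i$ generate.
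\epf

Corollary \ref{cor:measure} follows from this and the two theorems, since the quantum dimension of a non-trivial representation is strictly monotone in $q \in (0,1]$.

\subsection{The dimension function}

From now until the end of Section \ref{sect:infty}, $\C$ is a strict category of type $G$. Let $J \subset I$ have at most one element. Let $L = L_J$ be the corresponding Levi subgroup, $Q_J$ its root lattice, and $W_{\mu}$ its irreducible representation with highest weight $\mu$. Fix $\varpi \in P_+$ with $\varpi_j = 0$ exactly for $j \in J$, so that $W_{n\varpi}$ is one-dimensional. We write $\lambda \to \infty_J$ to mean that $\lambda_j \to \infty$ for all $j \notin J$, with no condition on the other coordinates. Equivalently, $\lambda$ eventually lies in $n\varpi + P_+$ for each $n$. (If $J = I$, a limit as $\lambda \to \infty_J$ means equality for all $\lambda$.) We use three standard properties of the fusion rules.
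\begin{itemize}
\item[(F1)] $V_{\lambda+\eta}$ occurs once in $V_{\lambda} \otimes V_{\eta}$, and every summand $V_{\kappa}$ has $\lambda+\eta-\kappa \in Q_+$. If $V_{\kappa} \subset V \otimes V_{\lambda}$ then $\kappa - \lambda$ is a weight of $V$.
\item[(F2)] If $\lambda+\eta-\kappa \in Q_J$, the multiplicity of $V_{\kappa}$ in $V_{\lambda} \otimes V_{\eta}$ is that of $W_{\kappa}$ in $W_{\lambda} \otimes W_{\eta}$. It is therefore at most one.
\item[(F3)] For fixed $V$ and $\lambda \to \infty_J$, the multiplicity of each $V_{\kappa}$ in $V \otimes V_{\lambda}$ is eventually that of $W_{\kappa}$ in $V|_L \otimes W_{\lambda}$.
\end{itemize}
We call $V_{\lambda+\eta}$ the Cartan component, and write $w: V_{\lambda+\eta} \to V_{\lambda} \otimes V_{\eta}$ for an isometry onto it. It is unique up to a phase.

\begin{Lemma} \label{lem:dim}
There is a homomorphism $\mu \mapsto t^{\mu}$ from $P$ to the positive reals such that $d(V) = \chi_V(t)$, and $d(\lambda+\mu)/d(\lambda) \to t^{\mu}$ as $\lambda \to \infty_{\emptyset}$. For each highest weight $\mu$ of $L$,
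$$\lim_{n \to \infty} d(n\varpi+\mu)/d(n\varpi) = \chi_{W_{\mu}}(t).$$
\end{Lemma}
\pf
In $V_{\kappa} \otimes V_{\lambda} \otimes V_{\eta}$ let $p_{12}$, $p_{23}$, $p_{123}$ be the projections onto the Cartan components of the indicated factors. Then $p_{123} \leq p_{23} p_{12} p_{23}$. The partial trace of $p_{23}$ over $V_{\eta}$ is a scalar, so taking traces gives
$$d(\kappa+\lambda+\eta) \, d(\lambda) \leq d(\kappa+\lambda) \, d(\lambda+\eta).$$
Thus $d(\lambda+\kappa)/d(\lambda)$ decreases when a dominant weight is added to $\lambda$. It is at least $1/d(\kappa)$, so it has a positive limit $t^{\kappa}$. This is multiplicative in $\kappa$ and extends to $P$. Now (F3) with $J = \emptyset$ gives $d(V) = \chi_V(t)$.

For regular dominant $\kappa$ we have $d(n\kappa)^{1/n} \to t^{\kappa}$, whilst $d(n\kappa) \geq t^{n(\kappa - \kappa_i \alpha_i)}$. Hence $t^{\alpha_i} \geq 1$. It follows that $d(n\varpi)/t^{n\varpi}$ lies between 1 and a polynomial in $n$. So the decreasing sequence $d((n+1)\varpi)/d(n\varpi)$ tends to $t^{\varpi}$.

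For dominant $\mu$ there is a coefficientwise inequality of classical characters
\begin{equation} \label{eqn:charineq}
\chi_{V_{n\varpi+\mu}} \geq \chi_{V_{n\varpi}} \, \chi_{W_{\mu}}.
\end{equation}
To see this, realise the duals of the three $G$-modules by the Borel--Weil theorem, as spaces of sections of homogeneous bundles on $G/L$. For $\mu$, choose a torus-invariant space of sections that maps isomorphically onto the fibre $W_{\mu}^{\ast}$ at the base point. A basis of this space is independent over the function field. So its tensor product with the sections of the line bundle for $n\varpi$ embeds in the sections for $n\varpi + \mu$.

For any highest weight $\mu$ of $L$, choose $n_0$ with $n_0\varpi+\mu$ dominant. Then (\ref{eqn:charineq}) gives $d(n\varpi+\mu) \geq d((n-n_0)\varpi) \, t^{n_0\varpi} \chi_{W_{\mu}}(t)$. Hence the lower limit of $d(n\varpi+\mu)/d(n\varpi)$ is at least $\chi_{W_{\mu}}(t)$. But by (F3), for any $V$ and large $n$,
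$$\sum_{\mu} [V|_L : W_{\mu}] \, \frac{d(n\varpi+\mu)}{d(n\varpi)} = d(V) = \sum_{\mu} [V|_L : W_{\mu}] \, \chi_{W_{\mu}}(t).$$
Every $W_{\mu}$ occurs in some $V|_L$, so each ratio converges as claimed.
\epf

\section{Restriction to Levi subgroups} \label{sect:levi}

\subsection{Asymptotics of the Cartan projections}

Let $e_{\lambda,\eta}$ be the projection of $V_{\lambda} \otimes V_{\eta}$ onto the summands $V_{\kappa}$ with $\lambda+\eta-\kappa \in Q_J$. For any object $Y$, let $e_{Y,\eta} \in \End(Y \otimes V_{\eta})$ be given by $e_{\lambda,\eta}$ on each simple summand $V_{\lambda}$ of $Y$. It is natural in $Y$. Note that $e_{n\varpi,\eta} = ww^{\ast}$ by (F2).

\begin{Lemma} \label{lem:key}
Let $V$ be an object of $\C$. Then
\begin{itemize}
\item[(a)] $\sup_{\eta} \| (1 - e_{V \otimes V_{\lambda},\eta}) (1_V \otimes e_{\lambda,\eta}) \| \to 0$ as $\lambda \to \infty_J$;
\item[(b)] $\epsilon_n(V) := \sup_{\eta} \| e_{V \otimes V_{n\varpi},\eta} - 1_V \otimes e_{n\varpi,\eta} \| \to 0$ as $n \to \infty$.
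\end{itemize}
\end{Lemma}
\pf
Choose an additive map $\ell: P \to \mathbb{R}$ with $\ell(\alpha_j) = 0$ for $j \in J$ and $\ell(\alpha_j) = 1$ otherwise. Let $h_{\lambda}$ act on the $V_{\tau}$-isotypic part of $V \otimes V_{\lambda}$ as $\ell(\tau - \lambda)$, and put $m_{\lambda} = \tr(h_{\lambda})$. Let $H$ act on the $V_{\sigma}$-isotypic part of $V \otimes V_{\lambda} \otimes V_{\eta}$ as $\ell(\sigma - \lambda - \eta)$, and put $A = h_{\lambda} \otimes 1 - H$. On a summand $V_{\sigma} \subset V_{\tau} \otimes V_{\eta}$, where $V_{\tau} \subset V \otimes V_{\lambda}$, the operator $A$ is the non-negative integer $\ell(\tau+\eta-\sigma)$. Hence
$$A \geq 1 - e_{V \otimes V_{\lambda},\eta} \geq 0.$$

Let $v: V_{\kappa} \to V_{\lambda} \otimes V_{\eta}$ be an isometry into the range of $e_{\lambda,\eta}$. Since $\ell(\kappa) = \ell(\lambda+\eta)$, the compression of $H$ by $1 \otimes v$ is $h_{\kappa}$. Since the partial trace of $vv^{\ast}$ over $V_{\eta}$ is a scalar, the compression of $h_{\lambda} \otimes 1$ has trace $m_{\lambda}$. So the compression of $A$ has trace $m_{\lambda} - m_{\kappa}$, and by (\ref{eqn:norm})
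\begin{equation} \label{eqn:monotone}
\| (1 - e_{V \otimes V_{\lambda},\eta}) (1 \otimes v) \|^2 \leq d(V)^2 (m_{\lambda} - m_{\kappa}).
\end{equation}
In particular $m_{\lambda+\eta} \leq m_{\lambda}$.

Write $\chi_V = \sum_{\mu} n_{\mu} e^{\mu}$ and put $m = d(V)^{-1} \sum_{\mu} n_{\mu} \ell(\mu) t^{\mu}$. By Lemma \ref{lem:dim} and (F3) for the empty set, $m_{\lambda} \to m$ as $\lambda \to \infty_{\emptyset}$. So $m_{\lambda} \geq m$ for all $\lambda$. As $\ell$ is constant on the weights of each $W_{\mu}$, the same lemma and (F3) for $J$ give $m_{n\varpi} \to m$. By monotonicity, $m_{\lambda} \to m$ as $\lambda \to \infty_J$. Thus (\ref{eqn:monotone}) tends to zero, uniformly in $\eta$ and $v$.

Now $e_{\lambda,\eta}$ is a sum of projections $vv^{\ast}$ with distinct $\kappa$. A given $V_{\sigma}$ occurs in $V \otimes V_{\kappa}$ for at most as many $\kappa$ as $V$ has weights. Estimating on each isotypic part separately, we obtain (a).

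For large $n$ and all $\eta$, the ranges of the two projections in (b) both have the multiplicities of $V|_L \otimes W_{n\varpi} \otimes W_{\eta}$, by (F2) and (F3). For equivalent projections $p$, $p'$ in a finite-dimensional $C^{\ast}$-algebra we have $\|p-p'\| = \|(1-p')p\|$. So (b) follows from (a).
\epf

\subsection{The categories $\C_J$}

Consider bounded families $T = (T_{\lambda})_{\lambda \in P_+}$ of morphisms $T_{\lambda}: V \otimes V_{\lambda} \to V' \otimes V_{\lambda}$. Each extends to a natural transformation $T_Y: V \otimes Y \to V' \otimes Y$. Regarded as morphisms $V \to V'$, they form a $C^{\ast}$-tensor category with
$$(1_U \otimes T)_Y = 1_U \otimes T_Y, \qquad (T \otimes 1_U)_Y = T_{U \otimes Y}.$$
It contains $\C$, through $f \mapsto (f \otimes 1)_{\lambda}$. Put $\|T\|_J = \limsup_{\lambda \to \infty_J} \|T_{\lambda}\|$. This is a $C^{\ast}$-seminorm, and by (F1) it does not increase on tensoring with $1_U$ on either side.

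\begin{Def}
The family $T$ is \emph{$J$-invariant} if, as $\lambda \to \infty_J$,
\begin{equation} \label{eqn:invariant}
\sup_{\eta} \| (T_{\lambda} \otimes 1 - T_{V_{\lambda} \otimes V_{\eta}}) (1_V \otimes e_{\lambda,\eta}) \| \to 0,
\end{equation}
and the same holds for $T^{\ast}$.
\end{Def}

Morphisms of $\C$ are $J$-invariant. Composites of $J$-invariant families are $J$-invariant, since $T_{V_{\lambda} \otimes V_{\eta}}$ commutes with $1 \otimes e_{\lambda,\eta}$ by naturality. If $T$ is $J$-invariant then so is $1_U \otimes T$. For $T \otimes 1_U$ we put $Y = U \otimes V_{\lambda}$ and must estimate
$$(T_Y \otimes 1 - T_{Y \otimes V_{\eta}}) (1_V \otimes 1_U \otimes e_{\lambda,\eta}).$$
By Lemma \ref{lem:key}(a) we may insert $1_V \otimes e_{Y,\eta}$ between the two factors, with an error tending to zero. The result tends to zero by (\ref{eqn:invariant}) for the simple summands of $Y$.

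So the $J$-invariant families form a tensor $\ast$-subcategory. Let $\C_J$ be its quotient by the families with $\|T\|_J = 0$, completed with respect to subobjects. An $\{i\}$-invariant family is $\emptyset$-invariant, and $\|T\|_{\emptyset} \leq \|T\|_{\{i\}}$. Writing $\C_i = \C_{\{i\}}$, we thus have unitary tensor functors
\begin{equation} \label{eqn:tower}
\C \longrightarrow \C_i \longrightarrow \C_{\emptyset},
\end{equation}
whose composite is the same for all $i$.

\begin{Thm} \label{thm:levi}
The category $\C_J$ is a unitary tensor category of type $L_J$. On fusion rings, the functors (\ref{eqn:tower}) are the classical restriction maps.
\end{Thm}
\pf
\emph{Step 1: construction of invariant families.}
For $A: V \otimes V_{\lambda} \to V' \otimes V_{\lambda}$ put $s_{\eta}(A) = (1 \otimes w^{\ast})(A \otimes 1_{V_{\eta}})(1 \otimes w)$. This does not depend on the phase of $w$, and $s_{\eta'} s_{\eta} = s_{\eta+\eta'}$. Take $\lambda = n\varpi$ and put $\epsilon_n = \epsilon_n(V) + \epsilon_n(V')$. The morphism $A \otimes 1$ intertwines $e_{V \otimes V_{\lambda},\eta}$ with $e_{V' \otimes V_{\lambda},\eta}$, and $(A \otimes 1) e_{V \otimes V_{\lambda},\eta}$ has norm $\|A\|$. So Lemma \ref{lem:key}(b) gives, for all $\eta$,
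\begin{equation} \label{eqn:almost}
\| (A \otimes 1)(1 \otimes w) - (1 \otimes w) s_{\eta}(A) \| \leq \epsilon_n \|A\|, \qquad \|s_{\eta}(A)\| \geq (1-\epsilon_n) \|A\|.
\end{equation}

Fix $n_0$ with $\epsilon_{n_0} < 1$, and take $A_0$ of this form at $n_0\varpi$, with $\|A_0\| = 1$. Define $T_{n_0\varpi+\eta} = s_{\eta}(A_0)$, and $T_{\lambda} = 0$ for all other $\lambda$. Then $\|T\|_J > 0$, and we claim that $T$ is $J$-invariant.

Let $\lambda = n\varpi + \lambda'$ with $n \geq n_0$ and $\lambda' \in P_+$. Put $A = T_{n\varpi}$ and $Y = V_{\lambda'} \otimes V_{\eta}$. Let $f$ be the projection of $V_{n\varpi} \otimes Y$ given by $e_{n\varpi,\sigma}$ on each simple summand $V_{\sigma}$ of $Y$. By (\ref{eqn:almost}), $\| (A \otimes 1_Y - T_{V_{n\varpi} \otimes Y})(1 \otimes f) \| \leq \epsilon_n$. Let $w: V_{\lambda} \to V_{n\varpi} \otimes V_{\lambda'}$. The range of $(w \otimes 1) e_{\lambda,\eta}$ lies under $f$, because two elements of $Q_+$ whose sum is in $Q_J$ both lie in $Q_J$. Writing $\widetilde{w} = 1 \otimes w \otimes 1$ and $e = 1 \otimes e_{\lambda,\eta}$, we find
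$$\widetilde{w} (T_{\lambda} \otimes 1) e \approx (A \otimes 1_Y) \widetilde{w} e \approx T_{V_{n\varpi} \otimes Y} \, \widetilde{w} e = \widetilde{w} \, T_{V_{\lambda} \otimes V_{\eta}} e,$$
with an error of at most $\epsilon_n$ at each of the first two steps. This proves (\ref{eqn:invariant}). The same argument applies to $T^{\ast}$. By (F3), with $n_0$ large, we conclude that
\begin{equation} \label{eqn:lower}
\dim \Hom_{\C_J}(V,V') \geq \dim \Hom_L(V|_L,V'|_L).
\end{equation}

\emph{Step 2: the simple objects.}
If $T$ is $J$-invariant then
\begin{equation} \label{eqn:propagate}
\sup_{\eta} \| T_{n\varpi+\eta} - s_{\eta}(T_{n\varpi}) \| \to 0,
\end{equation}
so $\|T\|_J = \lim_n \|T_{n\varpi}\|$. Take the limit of the Hilbert spaces $\Hom(V_{n\varpi+\mu}, V \otimes V_{n\varpi})$ along a free ultrafilter on $\mathbb{N}$. It has dimension $[V|_L : W_{\mu}]$. The limit of the $T_{n\varpi}$ defines an isometric $\ast$-functor from $\C_J$ to Hilbert spaces graded by the highest weights $\mu$ of $L$. By (\ref{eqn:lower}) this functor is full. Hence $\C_J$ is semisimple, with simple objects $S_{\mu}$, and $V \cong \bigoplus_{\mu} [V|_L : W_{\mu}] \, S_{\mu}$. In particular the unit is simple. Every object is a subobject of an object of $\C$, and so has a conjugate \cite[Theorem 2.4]{LR}.

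\emph{Step 3: the fusion rules.}
Let $p$ be a self-adjoint family representing a projection of $V$ with range $S_{\mu}$. As $\lambda \to \infty_J$, the distance from $p_{\lambda}$ to a projection tends to zero. We claim that the range of this projection has the multiplicities of $W_{\mu} \otimes W_{\lambda}$.

Choose a large $n$ for which $p_{n\varpi}$ is close to a projection $p'$ with range $V_{n\varpi+\mu}$. By (\ref{eqn:propagate}) and Lemma \ref{lem:key}(b), for all $\eta$ the element $(1 \otimes w) p_{n\varpi+\eta} (1 \otimes w^{\ast})$ is close to the projection $(p' \otimes 1) e_{V \otimes V_{n\varpi},\eta}$. By (F2) the latter has the multiplicities of $W_{n\varpi+\mu} \otimes W_{\eta} \cong W_{\mu} \otimes W_{n\varpi+\eta}$. Close projections are equivalent, so the claim follows.

Applying the claim twice to a tensor product of projections, evaluated at $n\varpi$, shows that $S_{\mu} \otimes S_{\mu'}$ decomposes as $W_{\mu} \otimes W_{\mu'}$. Applying it with $\lambda \to \infty_{\emptyset}$ shows that the image of $S_{\mu}$ in $\C_{\emptyset}$ has the character of $W_{\mu}$.
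\epf

We need one more property of the functor $\C \to \C_{\emptyset}$. Let $z_{\lambda}$ be the projection, in $\C_{\emptyset}$, of $V_{\lambda}$ onto its summand of weight $\lambda$.

\begin{Lemma} \label{lem:expect}
Let $J = \emptyset$, and fix $V$ and $\mu \in P$. For $\lambda = n\varpi$ with $n$ large, the map $f \mapsto (1_V \otimes z_{\lambda}) f z_{\lambda+\mu}$ is injective on $\Hom_{\C}(V_{\lambda+\mu}, V \otimes V_{\lambda})$.
\end{Lemma}
\pf
By Step 3, $z_{\lambda}$ is represented by the family $(e_{\lambda,\eta})_{\eta}$. So the image of $f$ is the family $(1_V \otimes e_{\lambda,\eta})(f \otimes 1) e_{\lambda+\mu,\eta}$. Now $(f \otimes 1) e_{\lambda+\mu,\eta}$ has norm $\|f\|$, and its range lies under $e_{V \otimes V_{\lambda},\eta}$. By Lemma \ref{lem:key}(b), each member of the family has norm at least $(1-\epsilon_n(V)) \|f\|$.
\epf

\section{Categories with the graphs $\mathcal{A}_{\infty}(G)$} \label{sect:infty}

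By Theorem \ref{thm:levi}, $\C_{\emptyset}$ is the category $\Hilb_P^{\omega}$ of $P$-graded Hilbert spaces, with associator given by some $\omega \in Z^3(P,\mathbb{T})$. We write $\F$ for both functors $\C \to \C_{\emptyset}$ and $\C_i \to \C_{\emptyset}$.

For each $i$ put $P_i = \{ \zeta \in P \mid \zeta_i = 0 \}$. The objects $S_{\zeta}$ of $\C_i$, for $\zeta \in P_i$, are invertible. If some weight $\gamma$ has $\gamma_i = 1$, fix one; we call this the first case. In the second case all $\mu_i$ are even, and we take $\gamma = \alpha_i$. In both cases $P = P_i \oplus \mathbb{Z}\gamma$, and $\C_i$ is generated by $Y = S_{\gamma}$ and the $S_{\zeta}$. A \emph{word} will mean a tensor product of these objects. There are unitaries $\phi_{\zeta}: S_{\zeta} \otimes Y \to Y \otimes S_{\zeta}$, unique up to a phase.

In the first case $\F(Y)$ has weights $\gamma$ and $\gamma - \alpha_i$. With $\delta = 2\gamma - \alpha_i$ there is an isometry $u: S_{\delta} \to Y \otimes Y$, unique up to a phase. It exhibits $Y \otimes S_{-\delta}$ as a dual of $Y$. Tensor functors preserve duals, so $\F(u)$ has a non-zero component in both of the bidegrees $(\gamma,\gamma-\alpha_i)$ and $(\gamma-\alpha_i,\gamma)$.

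\subsection{The associator on the torus}

Since $P$ is free abelian, the class of $\omega$ is determined by its alternation $\Alt \omega: \Lambda^3 P \to \mathbb{T}$.

\begin{Lemma} \label{lem:omega}
$\Alt \omega(\alpha_i, \mu, \mu') = 1$ for all $i$ and all $\mu, \mu' \in P$.
\end{Lemma}
\pf
Fix $\zeta \in P_i$, and choose unitaries $S_{\zeta} \otimes Z \to Z \otimes S_{\zeta}$ for the generators $Z$. By composition they give such unitaries for all words. As $\F(S_{\zeta})$ is a line, these become graded unitaries $b_Z$ on $\F(Z)$. In bidegree $(\mu,\mu')$ we have $b_{Z \otimes Z'} = \sigma(\mu,\mu') \, b_Z \otimes b_{Z'}$, where, up to inversion,
$$\sigma(\mu,\mu') = \frac{\omega(\zeta,\mu,\mu') \, \omega(\mu,\mu',\zeta)}{\omega(\mu,\zeta,\mu')}, \qquad \frac{\sigma(\mu,\mu')}{\sigma(\mu',\mu)} = \Alt \omega(\zeta,\mu,\mu').$$
If $f$ spans a one-dimensional space $\Hom(Z,Z')$, then $b_{Z'} \F(f) b_Z^{-1}$ is proportional to $\F(f)$.

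Taking $f = \phi_{\zeta'}$ shows that $\Alt \omega(\zeta,\mu,\zeta')$ is the same for all weights $\mu$ of $Y$. So $\Alt \omega(\zeta,\alpha_i,\zeta') = 1$. In the first case, taking $f = u$ gives $\sigma(\gamma,\gamma-\alpha_i) = \sigma(\gamma-\alpha_i,\gamma)$, so $\Alt \omega(\zeta,\alpha_i,\gamma) = 1$. In the second case this holds because $\gamma = \alpha_i$. The lemma follows since $P = P_i \oplus \mathbb{Z}\gamma$.
\epf

Thus $\Alt \omega$ descends to $P/Q$. Write $P/Q$ as a sum of cyclic groups with generators $g_a$, and define the trilinear form
$$\Phi_0(x,y,z) = \prod_{a<b<c} \Alt \omega(g_a,g_b,g_c)^{x_a y_b z_c}.$$
This is a 3-cocycle whose pullback to $P$ has the same alternation as $\omega$. We twist all the categories in (\ref{eqn:tower}) by $\Phi_0^{-1}$. Then $\omega$ becomes a coboundary, and \emph{we may assume that $\C_{\emptyset} = \Hilb_P$}. If $G$ is simple then $P/Q$ has at most two generators, and no twist is needed.

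Let $\xi_{\lambda} \in \F(V_{\lambda})$ be a unit vector of weight $\lambda$. By Lemma \ref{lem:expect} and a count of dimensions, for suitable $\lambda$ every vector of weight $\mu$ in $\F(V)$ is an expectation value
\begin{equation} \label{eqn:expect}
\langle f \rangle = (1 \otimes \xi_{\lambda}^{\ast}) \, \F(f) \, \xi_{\lambda+\mu}, \qquad f: V_{\lambda+\mu} \to V \otimes V_{\lambda}.
\end{equation}

\subsection{Rank one}

We let a homomorphism $K: P \to \mathbb{C}^{\times}$ act on vectors of weight $\mu$ as the scalar $K(\mu)$.

\begin{Prop} \label{prop:rankone}
For each $i$ there are $q_i > 0$, a homomorphism $K_i: P \to \mathbb{C}^{\times}$, and operators $E_i$ of degree $\alpha_i$ on the spaces $\F(Z)$, natural in $Z \in \C_i$, with the following properties. We have $|K_i(\mu)| = q_i^{\mu_i}$ and $K_i(\alpha_i) = q_i^2$. On a tensor product $E_i$ acts as $E_i \otimes 1 + K_i \otimes E_i$. Relation (\ref{eqn:Uq}) holds for $j = i$.
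\end{Prop}
\pf
We drop the index $i$. We define $E$ on $\F(Y)$, put $E = 0$ on each $\F(S_{\zeta})$, and extend it to words by the stated formula. It suffices to show that all morphisms between words commute with $E$, and that (\ref{eqn:Uq}) holds on $\F(Y)$. Indeed, when $K(\alpha) = q^2$, both sides of (\ref{eqn:Uq}) act on tensor products by the rule $x \mapsto x \otimes 1 + KK^{\ast} \otimes x$.

\emph{First case.} Let $v_+$, $v_-$ be unit vectors of weights $\gamma$, $\gamma-\alpha$ in $\F(Y)$. The range of $\F(u)$ is spanned by a unit vector $a \, v_+ \otimes v_- + b \, v_- \otimes v_+$ with $ab \neq 0$. The unitary $\F(\phi_{\zeta})$ is the flip followed by multiplication of $v_{\pm}$ by phases $c_{\pm}(\zeta)$. Put
$$q = |b/a|, \qquad K(\gamma) = -b/a, \qquad K(\zeta) = c_-(\zeta)/c_+(\zeta), \qquad E v_- = q^{1/2} v_+.$$
Then $K$ is multiplicative on $P_i$, by the uniqueness of the $\phi_{\zeta}$, and so extends to $P$. The morphism $(1 \otimes u^{\ast})(u \otimes 1): S_{\delta} \otimes Y \to Y \otimes S_{\delta}$ multiplies $v_+$ by $a\overline{b}$ and $v_-$ by $b\overline{a}$. It is therefore a non-zero multiple of $\phi_{\delta}$, and $K(\delta) = b\overline{a}/(a\overline{b})$. Hence
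$$K(\gamma-\alpha) = -\overline{a}/\overline{b}, \qquad K(\alpha) = q^2.$$
The values of $K(\gamma)$, $K(\gamma-\alpha)$ and $K(\zeta)$ say precisely that $u$, $u^{\ast}$ and $\phi_{\zeta}^{\pm 1}$ commute with $E$. So do the isomorphisms between words in the $S_{\zeta}$. Relation (\ref{eqn:Uq}) is immediate on $\F(Y)$.

The morphisms just listed generate a tensor subcategory in which every word has a dual. To see that it is full it is enough to consider $\Hom(S_{n\delta}, Y^{\otimes 2n})$, whose dimension is the $n$-th Catalan number. Each non-crossing pairing of $2n$ points gives an element of this space, built from $u$ and $\phi_{\delta}$. Its lexicographically leading term has $v_+$ at the left end of each arc and $v_-$ at the right end. These elements are therefore independent, and they span.

\emph{Second case.} The object $Y$ generates a category with the fusion rules of $SO(3)$. By \cite{Mro}, a compact quantum group with these fusion rules is the quantum automorphism group of a finite-dimensional $C^{\ast}$-algebra with a faithful state. For the quantum group defined by $\F$ this algebra is $\F(1 \oplus Y)$. It has dimension four and carries a non-trivial circle action, so it is $M_2$. The quantum group is then $SO_q(3)$ \cite{Sol}. Replacing $q$ by $q^{-1}$ if necessary, our grading is the standard one. This gives the required $E$ on the powers of $Y$, with $K(\alpha) = q^2$.

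Let $c_+(\zeta)$, $c_0(\zeta)$, $c_-(\zeta)$ be the phases by which $\F(\phi_{\zeta})$ multiplies the three weight vectors. The invariant vector in $\F(Y) \otimes \F(Y)$ has three non-zero components, and conjugation by $S_{\zeta}$ preserves the line it spans. So $c_+ c_- = c_0^2$. Put $K(\zeta) = c_-/c_0 = c_0/c_+$. Then $\phi_{\zeta}$ commutes with $E$. Using the $\phi_{\zeta}$ and isomorphisms between invertible objects, any morphism between words is brought to the form $f \otimes 1_{S_{\zeta}}$, with $f$ a morphism between powers of $Y$. So it too commutes with $E$.
\epf

\subsection{The commutation relations}

By (\ref{eqn:tower}), all the $E_i$ now act on the spaces $\F(V)$, naturally in $V \in \C$.

\begin{Lemma} \label{lem:commute}
For $i \neq j$ we have $K_i(\alpha_j) = \overline{K_j(\alpha_i)}$ and $E_i E_j^{\ast} = K_i(\alpha_j)^{-1} E_j^{\ast} E_i$.
\end{Lemma}
\pf
Choose dominant $\lambda$, $\mu$ with $\lambda_i > 0 = \lambda_j$ and $\mu_j > 0 = \mu_i$. Then $E_i E_i^{\ast} \xi_{\lambda} = c \, \xi_{\lambda}$ with $c > 0$, and $E_j^{\ast} \xi_{\mu} \neq 0$. The weights $\lambda - \alpha_j$ and $\mu - \alpha_j + \alpha_i$ do not occur in $V_{\lambda}$ and $V_{\mu}$ respectively. For $x = E_i^{\ast} \xi_{\lambda} \otimes \xi_{\mu}$ and $x' = \xi_{\mu} \otimes E_i^{\ast} \xi_{\lambda}$ we therefore get
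\begin{align*}
E_j^{\ast} E_i x & = c \, \overline{K_j(\lambda)} \, \xi_{\lambda} \otimes E_j^{\ast} \xi_{\mu}, & E_i E_j^{\ast} x & = c \, \overline{K_j(\lambda-\alpha_i)} \, \xi_{\lambda} \otimes E_j^{\ast} \xi_{\mu}, \\
E_j^{\ast} E_i x' & = c \, K_i(\mu) \, E_j^{\ast} \xi_{\mu} \otimes \xi_{\lambda}, & E_i E_j^{\ast} x' & = c \, K_i(\mu-\alpha_j) \, E_j^{\ast} \xi_{\mu} \otimes \xi_{\lambda}.
\end{align*}
The weight $\lambda+\mu-\alpha_i$ has multiplicity one in both tensor products and in $V_{\lambda+\mu}$. So $x$ and $x'$ both span this weight space of the Cartan component. By naturality the two ratios of $E_i E_j^{\ast}$ to $E_j^{\ast} E_i$ agree, which is the first assertion.

Put $Z = E_i E_j^{\ast} - K_i(\alpha_j)^{-1} E_j^{\ast} E_i$. By the first assertion the cross terms cancel, and $Z$ acts on tensor products as $Z \otimes 1 + K_i K_j^{\ast} \otimes Z$. Its degree $\alpha_i - \alpha_j$ lies in neither $Q_+$ nor $-Q_+$. So $Z \xi_{\kappa} = 0$ and $\xi_{\kappa}^{\ast} Z = 0$ for every $\kappa$. For $f$ as in (\ref{eqn:expect}),
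$$0 = (1 \otimes \xi_{\lambda}^{\ast}) \F(f) Z \xi_{\lambda+\mu} = (1 \otimes \xi_{\lambda}^{\ast}) (Z \otimes 1 + K_i K_j^{\ast} \otimes Z) \F(f) \xi_{\lambda+\mu} = Z \langle f \rangle.$$
Hence $Z = 0$.
\epf

\noindent\emph{Proof of Theorem \ref{thm:main}:}
Write $K_i(\mu) = q_i^{\mu_i} \psi_i(\mu)$, with $\psi_i$ a unitary character of $P$. By Proposition \ref{prop:rankone} and Lemma \ref{lem:commute},
$$q_i^{a_{ij}} = q_j^{a_{ji}}, \qquad \psi_i(\alpha_i) = 1, \qquad \psi_i(\alpha_j) \psi_j(\alpha_i) = 1.$$
It remains to remove the $\psi_i$. Order $I$, and choose unitary characters $\theta_i$ of $P$ with $\theta_i(\alpha_j) = \psi_j(\alpha_i)$ for $i < j$ and $\theta_i(\alpha_j) = 1$ for $i \geq j$. Then
\begin{equation} \label{eqn:theta}
\theta_i(\alpha_j) = \psi_j(\alpha_i) \theta_j(\alpha_i) \qquad \textrm{for all } i, j.
\end{equation}
This is the compatibility condition for the existence of a function $\Omega: P \times P \to \mathbb{T}$ with
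\begin{equation} \label{eqn:Omega}
\Omega(\mu+\alpha_i,\mu') = \theta_i(\mu')^{-1} \Omega(\mu,\mu'), \qquad \Omega(\mu,\mu'+\alpha_i) = (\psi_i\theta_i)(\mu)^{-1} \Omega(\mu,\mu').
\end{equation}
We may take $\Omega(0,\cdot) = \Omega(\cdot,0) = 1$. As $\theta_i$ and $\psi_i$ are characters, the coboundary $\partial\Omega$ is $Q$-periodic in each variable. So it is a 3-cocycle on $P/Q$.

Put $E_i' = E_i \theta_i$. By (\ref{eqn:theta}), Proposition \ref{prop:rankone} and Lemma \ref{lem:commute}, these operators satisfy (\ref{eqn:Uq}). By (\ref{eqn:Omega}), on a tensor product,
\begin{equation} \label{eqn:coproduct}
\Omega \, E_i' \, \Omega^{-1} = E_i' \otimes 1 + q_i^{\mu_i} \otimes E_i'.
\end{equation}
The submodule of $\F(V_{\lambda})$ generated by $\xi_{\lambda}$ is simple, by unitarity. A simple highest weight module for the relations (\ref{eqn:Uq}) is determined by its highest weight. So this submodule is the simple $G_q$-module of highest weight $\lambda$, and in particular satisfies the Serre relations. It has the Weyl character, so it is all of $\F(V_{\lambda})$.

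Thus $\F$ is a unitary equivalence of linear categories $\C \to \Rep G_q$. By (\ref{eqn:coproduct}), $\Omega$ makes it a tensor functor to $\Rep G_q$ twisted by $(\partial\Omega)^{\pm 1}$. Undoing the twist by $\Phi_0^{-1}$, and inverting the parameters that exceed 1, completes the proof.
\epf

\subsection{Compact quantum groups}

Let $\Omega: P \times P \to \mathbb{T}$ have $Q$-periodic coboundary. Conjugating the coproduct on the dual of $G_q$ by $\Omega$ gives a compact quantum group $G_q^{\Omega}$, as in \cite{NY1}. It contains the maximal torus of $G$.

\begin{Cor} \label{cor:cqg}
Let $G$ be simple and simply connected. Every compact quantum group which is not of Kac type, and whose irreducible representations have the fusion rules and dimensions of those of $G$, is isomorphic to some $G_q^{\Omega}$ with $0 < q < 1$.
\end{Cor}
\pf
Here $\Phi_0$ is trivial. So the proof above identifies the representation category with that of some $G_q^{\Omega}$, and $q \neq 1$ because the quantum and classical dimensions differ. The given quantum group thus arises from a dimension-preserving unitary fibre functor on $\Rep G_q^{\Omega}$. The quantum group $G_q^{\Omega}$ is coamenable, as it has the fusion rules and dimensions of $G$. For a coamenable quantum group, every such functor factors through the maximal quantum subgroup $\mathbb{K}$ of Kac type \cite{NY2}.

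The eigenspaces of the Woronowicz character, which acts on weight $\mu$ as $q^{\pm(2\rho,\mu)}$, are $\mathbb{K}$-invariant. Hence so is each line $\mathbb{C}\xi_{\lambda}$, and these lines give a homomorphism from $P$ to the one-dimensional representations of $\mathbb{K}$. By (\ref{eqn:expect}), $\mathbb{K}$ acts on every weight space through this homomorphism. So $\mathbb{K}$ is the torus. Fibre functors for the torus are 2-cocycles on $P$, which can be absorbed into $\Omega$.
\epf

\section{Categories with the graphs $\mathcal{A}_k(G)$} \label{sect:level}

In this section $G$ is simple and simply connected. We use Lusztig's quantum group with divided powers, at $q = e^{\hbar}$ with $\hbar \in \mathbb{C}$ near zero, and the following facts \cite{AP, Saw}. The Weyl modules $V_i$, $i \in I$, with fundamental highest weights are simple. Their tensor products $V_u$, for words $u$ in $I$, are tilting. They form a ribbon category $\W_{\hbar}$ whose morphism spaces have the same dimensions as for $G$, and vary holomorphically with $\hbar$. Let $\hbar = \pi i/m(k+h^{\vee})$, with $m$ the lacing number. Then $\C(\g,k)$ is obtained from $\W_{\hbar}$ by factoring out the negligible morphisms and adding sums and summands.

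\subsection{Diagrams}

A word $u$ has a weight $\lambda(u)$, the highest weight of $V_u$. Its \emph{height} is $\langle \lambda(u), \rho^{\vee} \rangle$. For each two-letter word $x$ and each word $y$ with $\lambda(y) < \lambda(x)$, fix bases of $\Hom(V_y,V_x)$ and $\Hom(V_x,V_y)$ that depend holomorphically on $\hbar$. We call their elements the \emph{raising} and \emph{lowering generators}. They include cups and caps. A \emph{diagram} is a composite of generators and crossings $c^{\pm 1}$, tensored with identities. Its height is the greatest height of a word that it passes through. Our treatment of diagrams follows the ideas of Kuperberg's spiders \cite{Kup} and Elias's light ladders \cite{Eli}.

\begin{Lemma} \label{lem:span}
For $\hbar = 0$, every morphism $V_u \to V_{u'}$ is a linear combination of diagrams whose height is the larger of the heights of $u$ and $u'$.
\end{Lemma}
\pf
Let $p_u$ be the projection of $V_u$ onto its Cartan component. We use Kostant's argument. If a vector lies in the Cartan component of every pair of tensor factors, then the Casimir element acts on it as on $V_{\lambda(u)}$, so it lies under $p_u$. Hence $1 - p_u$ is a polynomial, without constant term, in the projections onto the non-Cartan parts of pairs of factors. Each of these is a combination of terms consisting of a permutation, a lowering generator, a raising generator and a permutation.

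Let $f: V_u \to V_{u'}$, and let $h$ be the larger height. If $\lambda(u) = \lambda(u')$, subtract a multiple of a permutation so that $f p_u = 0$. Now $f = f(1-p_u)$ if $u$ has height $h$, and $f = (1-p_{u'})f$ if $u'$ has height $h$. This expresses $f$ through diagrams of height $h$ and morphisms between words of smaller height, so we may use induction on $h$.
\epf

A \emph{peak} is a diagram consisting of a raising generator, then a braid, then a lowering generator. A braid is \emph{layered} if its strands can be ordered so that the greater strand is on top at each crossing. Up to isotopy there are finitely many layered braids on a given word. By Lemma \ref{lem:span} and continuity, for small $\hbar$ the category $\W_{\hbar}$ satisfies a finite list of relations of the following forms, with coefficients holomorphic in $\hbar$.
\begin{itemize}
\item[(R0)] The crossings $c$ and $c^{-1}$ are mutually inverse, and a strand may be moved over or under any generator or crossing.
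\item[(R1)] $c_{i,j} = z_{ij} \, c_{j,i}^{-1}$ plus a combination of terms (raising generator)$\,\circ\,$(lowering generator), where $z_{ij} = 1$ at $\hbar = 0$.
\item[(R2)] Each peak whose braid is layered and has at most four strands is a combination of diagrams of smaller height.
\end{itemize}

\begin{Lemma} \label{lem:evaluate}
Over any commutative ring in which the $z_{ij}$ are invertible, the relations (R0)--(R2) reduce every closed diagram to a scalar.
\end{Lemma}
\pf
We show that every peak is a combination of diagrams of smaller height, by induction on the number of its crossings. Changing a crossing by (R1) multiplies the peak by a unit. It also adds composites of two peaks of the same height with fewer crossings. So we may change crossings freely.

At most four strands of the braid meet the two generators. Make the braid layered, with all the other strands above these. By (R0) the peak then equals $\beta' (D \otimes 1) \beta$. Here $\beta$ and $\beta'$ are braids on words of smaller height, and $D$ is a peak to which (R2) applies. This completes the induction.

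In a closed diagram of positive height, the greatest height is attained only in peaks. So the height can be lowered until the diagram is empty.
\epf

\begin{Lemma} \label{lem:full}
For all sufficiently small $\hbar$, the diagrams span every morphism space of $\W_{\hbar}$.
\end{Lemma}
\pf
For each dominant $\lambda$ fix a word $u(\lambda)$ of weight $\lambda$, with highest weight vector $\xi_{\lambda}$. A morphism $f: V_{u(\lambda)} \otimes V_i \to V_{u(\mu)}$ defines a functional $l_f$ on the weight space $V_i[\mu-\lambda]$, by $f(\xi_{\lambda} \otimes v) = l_f(v) \xi_{\mu}$. Let $N_{\lambda,i}^{\mu}$ be the classical multiplicity. We claim that there are $N_{\lambda,i}^{\mu}$ diagrams with linearly independent functionals.

For $\hbar = 0$ this follows from Lemma \ref{lem:span}, since a $G$-map $V_{\lambda} \otimes V_i \to V_{\mu}$ is determined by its functional. For any finite set of triples $(\lambda,i,\mu)$ it persists for small $\hbar$. By \cite{PRV}, $N_{\lambda,i}^{\mu}$ is the dimension of the space of $v \in V_i[\mu-\lambda]$ with $E_j^{\lambda_j+1} v = 0$ for all $j$. Choose $b$ with $E_j^{b+1} = 0$ on all the $V_i$. Let $\lambda'$ have coordinates $\min(\lambda_j,b)$, and put $\eta = \lambda - \lambda'$. Then $\mu - \eta$ is dominant and $N_{\lambda',i}^{\mu-\eta} = N_{\lambda,i}^{\mu}$. Tensor the diagrams for $(\lambda',i,\mu-\eta)$ on the left with the identity of $u(\eta)$, and reorder the letters by crossings. The functionals change only by a non-zero scalar. So finitely many triples suffice, and the claim holds.

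Let $u = i_1 \cdots i_s$. Take a path of dominant weights $0 = \lambda^0, \lambda^1, \ldots, \lambda^s = 0$, and choose one of the above diagrams for each step $(\lambda^{a-1},i_a,\lambda^a)$. Their composite is a morphism $V_u \to 1$. The number of these composites is $\dim \Hom(V_u,1)$.

Evaluate such a composite on $v_1 \otimes \cdots \otimes v_s$, where $v_a$ has weight $\kappa^a - \kappa^{a-1}$ for a second path $(\kappa^a)$. The result is zero unless $\kappa^a \leq \lambda^a$ for all $a$. If the two paths coincide, it is the product of the values of the functionals. By triangularity the composites are independent, so they span $\Hom(V_u,1)$. The general case follows using cups and caps.
\epf

\subsection{Deformation from infinite level}

\noindent\emph{Proof of Theorem \ref{thm:level}:}
Suppose that $\C^{(n)}$ are counterexamples at levels $k_n \to \infty$, and let $\hbar_n \to 0$ be the corresponding parameters. Fix a free ultrafilter on $\mathbb{N}$. Limits, and the phrase ``almost all $n$'', refer to it. Let $\mathcal{O}$ be the ring of bounded complex sequences, modulo equality for almost all $n$. It is a local domain with residue field $\mathbb{C}$. Its maximal ideal $\m$ consists of the sequences with limit zero.

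\emph{Step 1: two deformations of $\Rep G$.}
Each fixed fusion multiplicity of $\C^{(n)}$ is eventually classical. In orthonormal bases the associators are unitary matrices, so they define an associator over $\mathcal{O}$ on the multiplicity spaces of $\Rep G$. Call this monoidal category $\mathcal{B}$. Dimensions in $\C^{(n)}$ are Perron--Frobenius dimensions. They therefore equal the quantum dimensions of $\C(\g,k_n)$, and tend to the classical ones. So the reduction of $\mathcal{B}$ modulo $\m$ is a unitary tensor category of type $G$ with classical dimensions. By Theorem \ref{thm:main} it is $(\Rep G)^{\Phi}$. After twisting every $\C^{(n)}$ by $\Phi^{-1}$, we may assume that it is $\Rep G$.

The categories $\W_{\hbar_n}$ give a second deformation $\mathcal{B}'$ of $\Rep G$ over $\mathcal{O}$, since the idempotent defining each simple object is holomorphic near $\hbar = 0$.

\emph{Step 2: approximate solutions of the relations.}
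Let $x$ denote a choice of morphisms in $\C^{(n)}$, one for each generator and crossing. Let $\delta_n(x)$ be the largest norm of an error in the relations (R0)--(R2) of $\W_{\hbar_n}$. Lifting from $\Rep G$ gives choices $x_n^0$ with $\delta_n(x_n^0) \to 0$. Put $\epsilon_n = \delta_n(x_n^0)^{1/2}$, and let $x_n$ minimise
\begin{equation} \label{eqn:penalty}
\delta_n(x) + \epsilon_n \|x - x_n^0\|,
\end{equation}
taking $x_n = x_n^0$ if $\epsilon_n = 0$. Then $\|x_n - x_n^0\| \leq \epsilon_n$, and $\delta = (\delta_n(x_n))_n$ lies in $\m$. We claim that $\delta = 0$.

Suppose not. Modulo $\delta$, both $\mathcal{B}$ and $\mathcal{B}'$ satisfy the same relations. By Lemma \ref{lem:evaluate}, closed diagrams have the same values in both. By Lemma \ref{lem:span} and Nakayama's lemma, diagrams span the morphism modules between words in both. The pairing given by composing and closing up is perfect, since it is so modulo $\m$. Hence a combination of diagrams vanishes modulo $\delta$ in one category exactly when it does in the other. So $\mathcal{B}$ and $\mathcal{B}'$ are monoidally equivalent modulo $\delta$, by an equivalence matching the generators and crossings.

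This equivalence is a change of bases in the multiplicity spaces, which we lift to $\mathcal{O}$. The two associators now agree modulo $\delta$. Their difference modulo $\delta\m$ is $\delta$ times a 3-cocycle $\varphi$ in the Davydov--Yetter complex of $\Rep G$. The third cohomology of this complex is $(\Lambda^3 \g)^G \cong \mathbb{C}$ \cite[Section 7.22]{EGNO}.

Consider the squared dimension of a fundamental object, which is defined without a pivotal structure. Its first-order variation is a linear functional on this cohomology group. The functional is non-zero. Indeed, by Drinfeld's theorem \cite{Dri} the associator of the quantum group may be taken to be constant modulo $\hbar^2$, whilst the squared quantum dimension varies at order $\hbar^2$. Since $\mathcal{B}$ and $\mathcal{B}'$ have the same squared dimensions, $\varphi$ is a coboundary.

After a further change of bases, trivial modulo $\delta$, the associators therefore agree modulo $\delta\m$. Transport the generators and crossings of $\mathcal{B}'$ to $\mathcal{B}$. This gives choices $x_n'$ with $\|x_n' - x_n\| = O(\delta_n(x_n))$ and $\delta_n(x_n') = o(\delta_n(x_n))$. For almost all $n$ this decreases (\ref{eqn:penalty}), a contradiction.

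\emph{Step 3: the equivalence.}
For almost all $n$, the morphisms $x_n$ thus satisfy the relations of $\W_{\hbar_n}$ exactly. So closed diagrams have the same values in $\C^{(n)}$ as in $\W_{\hbar_n}$. The generators are still bases of their morphism spaces, and diagrams span the morphisms between two-letter words. Hence the span of the diagrams in $\C^{(n)}$ is closed under adjoints.

Let $f$ be a combination of diagrams that is negligible in $\W_{\hbar_n}$. Closing up is a non-zero multiple of the trace in both categories. So the image of $f$ in $\C^{(n)}$ is orthogonal to all diagrams, and satisfies $\tr(f^{\ast} f) = 0$. It is therefore zero. By Lemma \ref{lem:full} we obtain a monoidal functor $\C(\g,k_n) \to \C^{(n)}$.

This functor preserves the fundamental objects, which generate the fusion ring. It is thus the identity on the fusion ring, and hence an equivalence. This contradicts the choice of $\C^{(n)}$.
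\epf

\end{document}
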